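# The triple bubble theorem in hyperbolic three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard triple bubble is the unique least-area way to enclose and separate any three volumes in $\mathbb H^3$. We prove the same for the standard quadruple bubble when the total volume is below an absolute constant, with arbitrary volume ratios. Along the Möbius orbit of a cluster, the isoperimetric deficit solves an inhomogeneous wave equation whose initial data are Euclidean deficits. A sharp Lorentzian moment inequality shows that the source term is nonnegative.

## 1. Introduction

A *$k$-cluster* in $\mathbb H^n$ consists of disjoint finite-perimeter sets $\Omega_1,\dots,\Omega_k$ with volumes $v_i\in(0,\infty)$. Its exterior is $\Omega_0$, and its perimeter is $P(\Omega)=\frac12\sum_{i=0}^k\operatorname{Per}(\Omega_i)$. For $k\le n+1$, a cluster is *standard* if, in a conformal model, its finite cells are bounded and are a Möbius image of $k$ of the Voronoi cells of a centered regular $k$-simplex on $\mathbb S^n$. For each $v$ there is one standard cluster up to isometry. Let $T(v)$ be its perimeter. The multi-bubble conjecture asserts that standard clusters are the only minimizers.

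**Previous results.** In $\mathbb R^3$, the double bubble theorem is due to Hutchings, Morgan, Ritoré and Ros [HMRR], and the triple bubble theorem to Milman and Neeman [MN]. Recent preprints of Wang [W3], Lu–Wang–Xia–Zhang [LWXZ] and Xu [X] settle the full conjecture in $\mathbb R^n$ and $\mathbb S^n$.

The hyperbolic case is Problem 2 in Milman's survey [M, §9]. After partial results in [CF, C+], Wang proved that standard double bubbles minimize in $\mathbb H^n$ [W2], and proved the triple bubble theorem in $\mathbb H^2$ by analyzing planar networks [W1]. Milman and Xu showed that standard clusters are stable [MX]. To my knowledge, no minimality result was known for three or more bubbles in $\mathbb H^n$ with $n\ge3$.

**Theorem A.** *Every $3$-cluster in $\mathbb H^3$ with volumes $v$ satisfies $P(\Omega)\ge T(v)$. Equality holds only if $\Omega$ is standard, up to null sets.*

**Theorem B.** *Let $k=4$.*

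1. *There is $v_*>0$ such that the same conclusion holds in $\mathbb H^3$ whenever $v_1+\dots+v_4\le v_*$.*
2. *Let $\Omega^*$ be any standard quadruple bubble, contained in a bounded set $A\subset\mathbb H^3$. The same conclusion holds for all clusters in $A$ that have the volumes of $\Omega^*$ and are sufficiently $L^1$-close to it.*

Global minimality for four larger volumes, and for $k\ge3$ in dimensions $n\ge4$, is not proved here.

**Method.** The papers [W3, LWXZ, X] prove a spherical moment inequality by concavity in a Gram matrix, and then apply an elliptic maximum principle on the Möbius orbit. We follow this plan, but both steps meet an obstruction in negative curvature.

First, the equation on the orbit is a wave equation. We replace the maximum principle by the positivity in Kirchhoff's formula, which holds in three space dimensions and fails in higher ones (§6).

Second, Lorentzian Gram matrices do not form a convex set. Local concavity survives (§4). Its proof adapts Wang's use of rotations to remove fluxes and Xu's use of Brunn–Minkowski theory and the topology of the partition. To make it global, we study an extremal configuration through a positive semidefinite stress matrix, a device from rigidity theory [Co] (§5).

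## 2. Notation and quoted results

Throughout, $k\in\{3,4\}$. On $\mathbb R^4$ put $z\cdot z'=z_0z_0'-z_1z_1'-z_2z_2'-z_3z_3'$. Let $V_+$ be the open future cone, with $|z|=\sqrt{z\cdot z}$ there. Set
$$\mathbb H^3=\{y\in V_+:|y|=1\},\qquad K=\{z\in V_+:|z|\ge1\}.$$
A tuple $x=(x_1,\dots,x_k)$ is extended by $x_0=0$ unless stated otherwise, and $x_{ij}=x_i-x_j$. The *Laplacian* of symmetric weights $w_{ij}$, $0\le i,j\le k$, is $(Lx)_i=\sum_{j\ne i}w_{ij}x_{ij}$ for $1\le i\le k$.

We use these facts from [W1, §3].

**(S1)** Standard clusters are parametrized by $\kappa\in(1,\infty)^k$, and $\kappa\mapsto v$ is a diffeomorphism onto $(0,\infty)^k$. The cell $\Omega_i^*$ is where $\kappa_i-c_i^*\cdot y$ is largest among $i=0,\dots,k$. The vectors $c_1^*,\dots,c_k^*\in V_+$ are independent, and
$$c_i^*\cdot c_j^*=\kappa_i\kappa_j-\tfrac12(1+\delta_{ij}).$$

**(S2)** There is $t\in V_+$ with $c_i^*\cdot t=\kappa_i$ for all $i$. The weights $w^*_{ij}=\int_{\Sigma^*_{ij}}(t\cdot y-1)\,dA$, taken over the interfaces, are positive. If $F$ is their Laplacian and $B=F^{-1}$, then $DT=2\kappa$ and $D^2T=-2B$.

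**(S3)** A ball of radius $\operatorname{arccoth}\kappa_i$ has volume between $v_i$ and $\sum_jv_j$. Also, $T(v)$ is at most the total area of $k$ separate balls of volumes $v_i$.

By the discrete maximum principle, every entry of $B$ is positive. We also use two isoperimetric results.

**(E1)** Minimizing clusters in $\mathbb H^3$ exist for all volumes, and their finite cells are bounded [MN, Theorem 2.3].

**(E2)** In $\mathbb R^3$, standard $k$-clusters are the unique minimizers for $k=3$ [MN, Theorem 1.13] and for $k=4$ [W3, LWXZ, X]. The case $k=4$ is needed only for Theorem B.

Define the *moments* of a cluster by $N_i=3\int_{\Omega_i}y\,dy\in\mathbb R^4$. Sections 3–5 prove the following inequality.

**Theorem C.** *There is an absolute constant $\kappa_*$ with the following property. Suppose that $k=3$, or that $k=4$ and $\min_i\kappa_i>\kappa_*$. Then any disjoint bounded measurable sets with volumes $v=v(\kappa)$ satisfy*
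$$\sum_{i,j=1}^kB_{ij}\,N_i\cdot N_j\ \ge\ T(v).\tag{1}$$

## 3. Affine partitions

Fix $\kappa$. For $c\in V_+^k$, define the *scores* $\ell_i(z)=\kappa_i-c_i\cdot z$, with $\ell_0=0$, and let $\Phi=\max_i\ell_i$. We assume that the scores are distinct functions. This holds if $c=c^*$ or if the $\kappa_i$ are distinct. Put
$$K_i=K\cap\{\ell_i=\Phi\},\qquad \Omega_i(c)=K_i\cap\mathbb H^3.$$
These sets are compact for $i\ge1$. Let $N(c)$ be the moments of $\Omega(c)$.

Call $i$ *active* if $K_i$ has interior. For active $i\ne j$ let
$$W_{ij}=K_i\cap K_j,\qquad \Sigma_{ij}=W_{ij}\cap\mathbb H^3,\qquad w_{ij}=3\,m_{ij}(W_{ij}),$$
where $dm_{ij}=\delta(\ell_i-\ell_j)\,dz$ is the coarea measure on $\{\ell_i=\ell_j\}$. Set $w_{ij}=0$ if either label is inactive. Call $i,j$ *adjacent* if $w_{ij}>0$, and let $L$ be the Laplacian of these weights.

A $d$-dimensional polyhedron with at most $d$ facets is unbounded. Since $k\le4$, it follows that active labels have $|\Omega_i(c)|>0$, and that adjacent labels have an interface $\Sigma_{ij}$ of positive area. For active $i,j$, the function $\ell_i-\ell_j$ changes sign on $\mathbb H^3$. Along its zero set, its gradient has constant length $\sigma_{ij}=(\kappa_{ij}^2-c_{ij}\cdot c_{ij})^{1/2}>0$.

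The divergence theorem on $K_i$, applied to constant fields and to the field $z$, gives
$$N(c)=Lc,\qquad (L\kappa)_i=3|\Omega_i(c)|+12|K_i|.\tag{2}$$
If a field $Y$ is tangent to $W_{ij}$ and to its flat facets, then
$$\int_{W_{ij}}\operatorname{div}_{W_{ij}}Y\,dm_{ij}=-\int_{\Sigma_{ij}}Y\cdot y\,\frac{dA}{\sigma_{ij}}.\tag{3}$$

For $c=c^*$ we have $\sigma_{ij}=1$, and (3) with $Y=z-t$ gives $L=F$. Thus the standard moments are $N^*=Fc^*$, and $(F\kappa)_i=N_i^*\cdot t>0$. Comparing with the partition that has only the labels $0$ and $i$, we obtain
$$w^*_{i0}\le\frac{4\pi}{(\kappa_i^2-1)^2},\qquad 0<(F\kappa)_i\le\frac{4\pi\kappa_i}{(\kappa_i^2-1)^2}.\tag{4}$$
Integrating $\Delta_{\mathbb H^3}(c_i^*\cdot y)=3c_i^*\cdot y$ over $\Omega_i^*$ and summing gives $\sum_ic_i^*\cdot N_i^*=T(v)$. So standard clusters give equality in (1).

The function
$$H(c)=3\int_{\mathbb H^3}\Phi\,dy$$
is convex, and its gradient is $-N(c)$ for the pairing $\langle a,a'\rangle=\sum_ia_i\cdot a_i'$.

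Three active scores cannot agree on a hyperplane, since one would then be a convex combination of the other two. So triple ties among active labels have zero area in $\mathbb H^3$. If all labels are active, differentiation across the moving interfaces and dominated convergence show that $N$ is $C^1$ near $c$, with
$$DN[a]=-Sa,\qquad (Sa)_i=3\sum_{j\ne i}\int_{\Sigma_{ij}}(a_{ij}\cdot y)\,y\,\frac{dA}{\sigma_{ij}}.\tag{5}$$

## 4. Concavity in the Gram matrix

**Lemma 1.** *Suppose that $c_1,\dots,c_k$ are independent and all labels are active. Then the form $R(a)=\langle a,(S+L)a\rangle$ on $(\mathbb R^4)^k$ has at most $k$ positive directions.*

*Proof.* Let $\psi=(z\cdot z-1)/2$ on $K$, and $\psi=0$ elsewhere. It is log-concave, because on $K$ the function $\sqrt{2\psi}$ is the Lorentz norm of $(z,1)\in\mathbb R^{1,4}$, which is concave. For adjacent $i,j$ define the flux
$$\Lambda_{ij}(a)=\int_{W_{ij}}a_{ij}\cdot z\,dm_{ij}.$$
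By Prékopa's theorem on marginals [Pr], the function
$$f_{ij}(s)=\int_{\{\ell_i=\ell_j=\Phi\}}\psi(z+sa_{ij})\,dm_{ij}$$
is log-concave. We have $f_{ij}(0)>0$, $f_{ij}'(0)=\Lambda_{ij}(a)$, and
$$3f_{ij}''(0)=w_{ij}\,a_{ij}\cdot a_{ij}+3\int_{\Sigma_{ij}}(a_{ij}\cdot y)^2\frac{dA}{\sigma_{ij}}.$$
The right sides sum to $R(a)$. Hence $R\le0$ on $\ker\Lambda$.

Let $\mathcal X=\{(Xc_i)_i:X\in\mathfrak{so}(1,3)\}$. Since $N$ is Lorentz equivariant, $-S(Xc)=XN=L(Xc)$. So $\mathcal X\subset\ker(S+L)$, and $R\le0$ on $\mathcal X+\ker\Lambda$. It remains to show that $\Lambda(\mathcal X)$ has codimension at most $k$ in the space of antisymmetric functions on adjacent pairs.

The vector $Xc_{ij}$ is tangent to $W_{ij}$. Integrating the derivative of $\psi$ in this direction gives
$$\Lambda_{ij}(Xc)=\sum_{l\ne i,j}\tau_{ijl}\,(Xc_i\cdot c_j+Xc_j\cdot c_l+Xc_l\cdot c_i),$$
where
$$\tau_{ijl}=\int_{K_i\cap K_j\cap K_l}\psi\,\delta(\ell_i-\ell_j)\,\delta(\ell_i-\ell_l)\,dz.$$
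This number is symmetric in $i,j,l$. By independence, it is positive exactly when the triple face meets $\operatorname{int}K$, and then the three labels are pairwise adjacent.

Suppose that an antisymmetric function $\eta$ annihilates $\Lambda(\mathcal X)$. Extend it by zero to all pairs. By independence we can choose $X$ with $Xc_i\cdot c_j=\eta(i,j)+\eta(j,0)+\eta(0,i)$. Then
$$0=\sum_{i<j}\eta(i,j)\Lambda_{ij}(Xc)=\sum_{i<j<l}\tau_{ijl}\big(\eta(i,j)+\eta(j,l)+\eta(l,i)\big)^2.$$
So $\eta$ sums to zero around every triple face in $\operatorname{int}K$. That set is convex, and quadruple ties have codimension three. Hence $\eta$ sums to zero over the walls crossed by any generic loop in $\operatorname{int}K$. Each $K_i$ is convex, so $\eta(i,j)=x_i-x_j$ on adjacent pairs for some $x\in\mathbb R^k$. The annihilator therefore has dimension at most $k$. ∎

For $N\in V_+^k$ define
$$\mathcal V(N)=\min_{c\in V_+^k}\big(H(c)+\langle c,N\rangle\big).$$
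The minimum exists, because $\langle c,N\rangle\to\infty$ as $c\to\infty$, and $H\to\infty$ if some $|c_i|\to0$. The function $\mathcal V$ is concave, hence continuous. It is Lorentz invariant, so on independent tuples it depends only on the Gram matrix $M=(N_i\cdot N_j)$. These Gram matrices form the open set $\mathcal M$ of symmetric matrices with positive entries and signature $(1,k-1)$.

**Lemma 2.** *If the $\kappa_i$ are distinct, then $\mathcal V$ is $C^2$ on $\mathcal M$ and concave along every segment contained in $\mathcal M$.*

*Proof.* Let $N$ be independent and let $c$ be a minimizer. Then $N=N(c)=Lc$. So $c$ is independent, all labels are active, and $L$ is positive definite.

If $\langle a,Sa\rangle=0$, then $a_{ij}\cdot y=0$ on each interface. No interface is totally geodesic, since $\kappa_{ij}\ne0$. Thus $La=0$, and so $a=0$. Hence $S$ is positive definite. By the inverse function theorem, $\mathcal V$ is $C^2$ near $N$, with gradient $c$.

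Choose an $S$-orthonormal basis with $La^\alpha=\lambda_\alpha Sa^\alpha$. The form $\langle a,La\rangle$ is nondegenerate and has exactly $k$ positive directions. So $k$ of the $\lambda_\alpha$ are positive, and by Lemma 1 the others are at most $-1$. In both cases $1+1/\lambda_\alpha\ge0$.

Lift the segment locally to a smooth path $N(s)$. Contracting $\ddot M=0$ with $L^{-1}$ gives $\langle c,\ddot N\rangle=-\langle\dot N,L^{-1}\dot N\rangle$. Write $\dot c=\sum x_\alpha a^\alpha$. Since $\dot N=-S\dot c$,
$$\ddot{\mathcal V}=\langle\dot c,\dot N\rangle+\langle c,\ddot N\rangle=-\sum_\alpha x_\alpha^2\Big(1+\frac1{\lambda_\alpha}\Big)\le0.\qquad∎$$

We now drop the volume constraint. Consider densities $\theta_1,\dots,\theta_k\ge0$ on $\mathbb H^3$ with $\sum\theta_i\le1$ and finite moments $N_i=3\int\theta_i\,y\,dy$. Put
$$\mathcal P(\theta)=6\sum_i\kappa_i\int\theta_i-\langle N,BN\rangle,\qquad \mathcal P^*=6\sum_i\kappa_iv_i(\kappa)-T(v(\kappa)).$$
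Thus $\mathcal P^*$ is the value at the standard cluster. Theorem C follows once we show that $\mathcal P\le\mathcal P^*$.

**Lemma 3.** *For every $\kappa$, the inequality $\mathcal P(\theta)\le\mathcal P^*$ holds under the condition*
$$N_i\cdot z=N_i^*\cdot z^*\quad(1\le i\le k)\qquad\text{for some }z,z^*\in V_+.\tag{C}$$
*This condition is open in $(N,\kappa)$.*

*Proof.* Openness follows from the independence of the $N_i^*$. By continuity we may therefore assume that the $\kappa_i$ are distinct. Condition (C) forces $N_i\ne0$, so $N\in V_+^k$. Since $\sum\theta_i\ell_i\le\Phi$ for every $c$,
$$\mathcal P(\theta)\le2\mathcal V(N)-\operatorname{tr}(BM),$$
with equality for the standard cluster. To bound the right side, we may perturb $N$ to be independent.

Let $\nu\in\mathbb R^k$ be the common vector in (C). Both $M$ and the standard Gram matrix $M^*$ are negative definite on $\nu^\perp$ and have positive entries. So the segment between them lies in $\mathcal M$. The gradient of $\mathcal V$ at $N^*$ is $c^*=BN^*$, so $2\mathcal V-\operatorname{tr}(BM)$ is stationary at $M^*$. By Lemma 2, its value at $M$ is at most $\mathcal P^*$. ∎

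## 5. Proof of Theorem C

By continuity and relabeling, assume $\kappa_1<\dots<\kappa_k$. We show that $\mathcal P$ has a maximizer and that the maximizer satisfies (C).

### 5.1. The maximizer

Let $\bar N=\sum N_i$. Then $|\bar N|\ge3\sum\int\theta_i$, so
$$\mathcal P\le2\kappa_k|\bar N|-(\min B_{ij})|\bar N|^2.$$
Also $\sup\mathcal P>0$, as small densities show. Hence $|\bar N|$ is bounded along a maximizing sequence. After isometries, $\bar N$ points along the time axis, so $\sum\int\theta_iy_0$ is bounded.

Pass to a weak-$*$ limit. The volumes converge by tightness. The term
$$\langle N,BN\rangle=9\sum B_{ij}\iint\theta_i(y)\theta_j(y')\,y\cdot y'$$
is lower semicontinuous, because its kernel is positive and continuous. So a maximizer $\theta\ne0$ exists.

Put $c=BN\in V_+^k$, and use the notation of §3 for this $c$. For any competitor $\theta'$,
$$\mathcal P(\theta')-\mathcal P(\theta)=6\sum_i\int(\theta_i'-\theta_i)\ell_i-\langle N'-N,B(N'-N)\rangle.\tag{6}$$
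Varying $\theta$ along segments shows that it maximizes $\sum\int\theta_i\ell_i$. Thus $\theta_i=\mathbf 1_{\Omega_i(c)}$, and
$$Fc=N=Lc.\tag{7}$$

**Lemma 4.** *The matrix $F-L$ is positive semidefinite.*

*Proof.* If $c$ is independent, then $F=L$ by (7). Otherwise choose $e$ orthogonal to all $c_i$, with $e\cdot e=-1$. Fix $x\in\mathbb R^k$. Discard the inactive labels, and use the affine partition with vectors $c_i+sx_ie$ as a competitor.

Formula (3) with $Y=(f\cdot z)e$, for arbitrary $f\in\mathbb R^4$, shows that $S(xe)=-(Lx)e$. By (5), $N'-N=s(Lx)e+o(s)$. Taylor expansion of $H$ shows that the first term on the right of (6) is $-s^2x^TLx+o(s^2)$. Maximality now gives $LBL\preceq L$. So the eigenvalues of $B^{1/2}LB^{1/2}$ lie in $[0,1]$. ∎

### 5.2. Its combinatorics

A *clique* is a set of pairwise adjacent labels. Write $g_i=\Phi-\ell_i\ge0$ for $0\le i\le k$.

**Lemma 5.** *One of the following holds.*

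**(a)** *There is a clique $Q$ with $|Q|\ge3$ such that every other score is a convex combination of the scores of $Q$ plus a nonnegative constant.*

**(b)** *We have $k=4$, and the labels split into a clique $Q$ of size three and an adjacent pair $r,r'$, with*
$$\lambda_r\ell_r+\lambda_{r'}\ell_{r'}=\sum_{i\in Q}\lambda_i\ell_i+\delta.\tag{8}$$
*Here $\delta\ge0$, and the coefficients on each side are positive and sum to one.*

*Proof.* Extend $F-L$ to a symmetric matrix $Z$, indexed by $0,\dots,k$, with zero row sums. Then $Z_{ij}=w_{ij}-w^*_{ij}$ for $i\neq j$. By Lemma 4, $Z_{ij}=(\omega_i,\omega_j)$ for vectors $\omega_i$ spanning a Euclidean space of dimension $\operatorname{rank}Z$, and $\sum\omega_i=0$. By (7), this rank is at most $k-\dim\operatorname{span}(c_i)\le 3$, and $b=\sum g_i(z)\omega_i$ does not depend on $z$.

Call a single active label, or an adjacent pair, a *contact*. We record three facts.

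1. If $i\ne j$ and $(\omega_i,\omega_j)\ge0$, then $i,j$ are adjacent.
2. If $r$ is inactive, then $N_r=0$, so
$$(\omega_r,b)=\sum_jw^*_{rj}(g_r-g_j)=-(F\kappa)_r<0.$$
3. For $u\ne0$ put $\lambda_i=(\omega_i,u)$. Then $\sum\lambda_i=0$ and $\sum\lambda_i\ell_i=-(b,u)$. If $\{i:\lambda_i>0\}$ is a contact, then $(b,u)\le0$. The inequality is strict if some active label has $\lambda_i<0$.

For the last fact, evaluate $\sum\lambda_ig_i$ at a point where $g_i$ vanishes on the contact and is positive for all other active labels.

*Rank 0.* All labels form a clique, which is (a).

*Rank 1.* Choose $u$ with $(b,u)\ge0$. By fact 2, labels with $\lambda_i\ge0$ are active, and either $(b,u)>0$ or all labels are active. Facts 1 and 3 then show that at least three $\lambda_i$ are positive. The set $Q=\{\lambda_i\ge0\}$ is a clique. One negative entry gives (a), and two give (b).

*Rank 2.* Identify the space with $\mathbb C$ so that $b\ge0$ is real. The open upper and lower half-planes each contain some $\omega_i$. By facts 1 and 2, each contains at most one inactive label.

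We claim that, after conjugating if necessary, some $\omega_q$ has argument $\vartheta\in(\pi/2,\pi)$, while any other vector in the upper half-plane has argument less than $\vartheta-\pi/2$. This is clear if one half-plane contains just one label and that label is inactive. Otherwise both half-planes contain active labels. One of them contains at most two labels, and by fact 3 these do not form a contact. So it contains exactly two vectors, at an obtuse angle. This proves the claim.

Take $u$ of argument $\vartheta-\pi/2$, so that $\lambda_q=0$, and let $Q=\{\lambda_i>0\}$. The vectors of $Q$ have arguments in $(\vartheta-\pi,\vartheta-\pi/2)$, so its labels are active and pairwise adjacent. Either $(b,u)>0$ or all labels are active, so fact 3 gives $|Q|\ge3$. Thus $k=4$, $|Q|=3$, and the one remaining label $p$ has $\lambda_p<0$. This expresses $\ell_p$ as in (a).

By the claim, $\arg\omega_p\in[-\pi,\vartheta-\pi)$. Now take $u$ of argument $\arg\omega_p+\pi/2$. Then $(b,u)\ge0$, $\lambda_p=0$ and $\lambda_q<0$. By fact 3, no label of $Q$ has $\lambda_i<0$. This expresses $\ell_q$ as in (a).

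*Rank 3.* We show that this is impossible. The $c_i$ are parallel, so the scores are affine functions of one variable. Order the active labels by $|c_i|$. Only consecutive ones are adjacent.

If there is a middle active label $j$, put $f_i=|c_i|-|c_j|$ for $0\le i\le k$. Then $Zf=0$, and no label with $f_i>0$ is adjacent to one with $f_i<0$. Hence
$$0\le f_+^TZf_+=f_+^TZf_-<0,$$
a contradiction. Otherwise there are just two active labels. At a point of their interface, the inactive label with the largest $g_r$ contradicts fact 2. ∎

### 5.3. A separating vector

Suppose that (C) fails. Since $N=Fc$ and $N^*=Fc^*$, the convex cones $\{(c_i\cdot z)_i:z\in V_+\}$ and $\{(c_i^*\cdot z)_i:z\in V_+\}$ are disjoint. So there is $\mu\in\mathbb R^k\setminus\{0\}$ with
$$\sum\mu_ic_i\cdot z\ \ge\ 0\ \ge\ \sum\mu_ic_i^*\cdot z\qquad(z\in V_+).$$
Put $\mu_0=-\sum_{i\ge1}\mu_i$ and $\|\mu\|^2=\sum_{i=0}^k\mu_i^2$. The vector $\sum\mu_ic_i^*$ is nonzero, causal and past directed. Pairing it with $t$ gives $\sum\mu_i\kappa_i<0$. By (S1), its Lorentz square is $(\sum\mu_i\kappa_i)^2-\frac12\|\mu\|^2\ge0$. Therefore
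$$\sum_{i=0}^k\mu_i\ell_i(z)\ \le\ \sum_i\mu_i\kappa_i\ \le\ -\frac{\|\mu\|}{\sqrt2}\qquad\text{for all }z\in V_+.\tag{9}$$
It remains to contradict (9).

### 5.4. Three cells

First we show that *any two of the sets $K_i$ meet*. By Lemma 5, we need only treat a clique $Q=\{i,j,l\}$ with one further label $r$ as in (a).

Choose $p_l\in W_{ij}$ with $g_l(p_l)>0$, and choose $p_i,p_j$ in the same way. Let $z\in K$ be their convex combination with weights proportional to $1/g_i(p_i)$, $1/g_j(p_j)$ and $1/g_l(p_l)$. At $z$ the three scores of $Q$ agree, and $\ell_r$ is at least their common value. Along the segment from $z$ to $p_l$ we have $\ell_i=\ell_j\ge\ell_l$, while $\ell_r-\ell_i$ passes from nonnegative to nonpositive. So $K_r$ meets $K_i\cap K_j$. By symmetry it also meets $K_l$.

If $\mu$ had at most two positive entries, then $\sum\mu_i\ell_i\ge0$ at a common point of the corresponding $K_i$, contrary to (9). So it has three positive entries and one negative entry, normalized as $\mu_r=-1$. We have $r\ne0$ because $\sum\mu_i\kappa_i<0$.

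Call the other labels $0,i,j$, and take $p\in K_i\cap K_j$. Then (9) gives
$$(1-\mu_0)\Phi(p)-\ell_r(p)\le-\sqrt{(1+\mu_0^2)/2}\le-\mu_0.$$
Since $\ell_r\le\Phi$, we get $\Phi(p)\ge1$, and then $\ell_r(p)\ge1$. Thus all three finite scores are at least $1$ at $p$, so
$$|c_l|\le c_l\cdot p\le\kappa_l-1\qquad(l=1,2,3).$$

The ball $\{\ell_1>0\}\subset\mathbb H^3$ is covered by the finite cells. Its radius $\varrho$ satisfies $\cosh\varrho=\kappa_1/|c_1|$, so $\sinh\varrho\ge\sqrt{2\kappa_1-1}/(\kappa_1-1)$. Its moment has norm $4\pi\sinh^3\varrho$. By (7) and (4),
$$4\pi\frac{(2\kappa_1-1)^{3/2}}{(\kappa_1-1)^3}\le\sum_lN_l\cdot p=\sum_lw^*_{l0}\,c_l\cdot p\le\frac{12\pi}{(\kappa_1-1)(\kappa_1+1)^2}.$$
That is,
$$(2\kappa_1-1)^{3/2}\Big(\frac{\kappa_1+1}{\kappa_1-1}\Big)^2\le3.$$
Both factors exceed $1$. The first exceeds $5$ if $\kappa_1\ge2$, and the second is at least $9$ if $\kappa_1\le2$. This contradiction proves Theorem C for $k=3$.

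### 5.5. Four cells

Let $\kappa_1$ be large, and put $\varepsilon=\max_{\mathbb H^3}\Phi>0$. All implied constants below are absolute.

*Step 1: $\varepsilon=O(1/\kappa_1)$.* For $i\ge1$ and $y\in\Omega_i(c)$, equations (7) and (4) give
$$3|\Omega_i(c)|\le N_i\cdot y=(F\kappa)_i-\sum_jw^*_{ij}(\ell_i-\ell_j)(y)\le(F\kappa)_i=O(\kappa_i^{-3}).$$
The positive part of $\ell_j$ is $\sqrt{2\kappa_j\varepsilon}$-Lipschitz on $\mathbb H^3$, because $\kappa_j-|c_j|\le\varepsilon$.

At a maximum point of $\Phi$, the function $\max_{j\le i}\ell_j-\max_{j<i}\ell_j$ is at least $\varepsilon/4$ for some $i\ge1$. It is therefore positive on a ball of radius $\frac1{12}\sqrt{\varepsilon/\kappa_i}$. That ball is covered by the cells with labels at least $i$, whose total volume is $O(\kappa_i^{-3})$. Hence $\varepsilon=O(1/\kappa_i)=O(1/\kappa_1)$.

*Step 2: there is $z\in V_+$ at which all scores are $O(\varepsilon)$.* For $i\ge1$, let $d_i$ be the distance to $c_i/|c_i|$. On $\mathbb H^3$,
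$$\ell_i=(\kappa_i-|c_i|)-|c_i|(\cosh d_i-1).$$
If $\ell_i(y)=O(\varepsilon)$, then $|c_i|=\kappa_i+O(\varepsilon)$, and consequently
$$d_i(y)^2=O(\varepsilon/\kappa_i),\qquad \ell_i(y')=O\big(\varepsilon+\kappa_i\,d(y,y')^2\big)\quad\text{if }d(y,y')\le1.\tag{10}$$

Let $Q$ be as in Lemma 5, and let $j$ be its largest label. By (10), $\Omega_j(c)$ has diameter $O(\sqrt{\varepsilon/\kappa_j})$. It meets each of the other cells of $Q$. So, by (10) again, all scores of $Q$ are $O(\varepsilon)$ throughout $\Omega_j(c)$. In case (a) the remaining scores lie between $-O(\varepsilon)$ and $\varepsilon$ there, and we are done.

In case (b), write $Q=\{h,i,j\}$ and assume $\lambda_r\ge\frac12$. Take $y\in\Omega_j(c)$. By (8), all scores except possibly $\ell_{r'}$ are $O(\varepsilon)$ at $y$.

Next take $y'\in\Sigma_{rr'}$ and $p\in\Sigma_{ij}$. Evaluating (8) at these two points gives
$$\lambda_hg_h(y')\le\delta\le\lambda_hg_h(p).$$
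So $g_h(y')=O(\varepsilon)$, and likewise $g_i(y')=O(\varepsilon)$. Thus all scores except possibly $\ell_j$ are $O(\varepsilon)$ at $y'$.

Let $l$ be the largest label other than $j$ and $r'$. By (10),
$$d(y,y')^2=O(\varepsilon/\kappa_l),\qquad \ell_j(y')=O(\varepsilon+\varepsilon\kappa_j/\kappa_l).$$
One of $y,y'$ serves as $z$ unless $l<j$, $\ell_{r'}(y)<0$ and $\ell_j(y')<0$. In that remaining case put
$$x=-\frac{\ell_{r'}(y)}{\kappa_{r'}},\qquad x'=-\frac{\ell_j(y')}{\kappa_j},\qquad \eta=\Big(1+\frac1x+\frac1{x'}\Big)^{-1},\qquad z=\frac\eta x\,y+\frac\eta{x'}\,y'.$$
For every label $q$,
$$\ell_q(z)=\frac\eta x\,\ell_q(y)+\frac\eta{x'}\,\ell_q(y')+\eta\kappa_q.$$
For $q=r'$ and $q=j$, the uncontrolled term cancels $\eta\kappa_q$. For the other labels, $\eta\kappa_q\le x'\kappa_l=O(\varepsilon)$. This completes Step 2.

Steps 1 and 2 contradict (9) once $\kappa_1$ exceeds an absolute constant. Theorem C is proved. ∎

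## 6. The wave equation

For $\xi\in\mathbb R^3$ and $\rho>0$, put
$$\phi(x)=\frac{2\rho}{|x-\xi|^2-\rho^2}.$$
The metric $g_{\xi,\rho}=\phi^2|dx|^2$ makes $\{|x-\xi|>\rho\}\cup\{\infty\}$ a copy of $\mathbb H^3$. An isometry onto the hyperboloid is
$$y(x)=\frac{\big(|x-\xi|^2+\rho^2,\ 2\rho(x-\xi)\big)}{|x-\xi|^2-\rho^2}=\rho\,(\partial_\rho,\nabla_\xi)\log\phi.\tag{11}$$

Let $\Omega$ be a bounded cluster in the model $g_{0,1}$. After an isometry, its finite cells lie in a compact subset of $\{1<|x|<\infty\}$. Keep these sets fixed. Let $P(\xi,\rho)$, $V(\xi,\rho)$ and $N(\xi,\rho)$ be their perimeter, volumes and moments in $g_{\xi,\rho}$, with moments computed through (11). We work near the cone
$$\Gamma=\{(\xi,\rho):|\xi|=1-\rho,\ 0<\rho\le1\}.$$

The functions $\rho^{-2}P$ and $\rho^{-3}V$ extend smoothly to $\rho=0$. At $(\zeta,0)$, with $\zeta\in\mathbb S^2$, they are the Euclidean perimeter and volumes of the image $\Omega^\zeta$ of $\Omega$ under the inversion $x\mapsto2(x-\zeta)/|x-\zeta|^2$. Let $T_E$ be the Euclidean standard profile, and put
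$$J_E(\zeta)=P_{\mathbb R^3}(\Omega^\zeta)-T_E\big(|\Omega^\zeta_1|,\dots,|\Omega^\zeta_k|\big).$$

**Proposition 6.** *If $\Omega$ satisfies (1) in every metric $g_{\xi,\rho}$ with $(\xi,\rho)\in\Gamma$, then*
$$P(\Omega)-T(v)\ \ge\ \frac1{4\pi}\int_{\mathbb S^2}J_E(\zeta)\,d\zeta.\tag{12}$$

*Proof.* Let $\Box=\rho^2(\partial_\rho^2-\Delta_\xi)-2\rho\,\partial_\rho$. Direct differentiation gives $\Box\log\phi=-3$. With (11) and $y\cdot y=1$, this yields $\Box\phi^p=p(p-3)\phi^p$. Area has density $\phi^2$ and volume has density $\phi^3$, so
$$(\Box+2)P=0,\qquad \Box V_i=0,\qquad \rho\,(\partial_\rho,\nabla_\xi)V_i=N_i.$$
Put $J=\rho^{-2}\big(P-T(V)\big)$. Since $D^2T=-2B$, the chain rule gives
$$(\partial_\rho^2-\Delta_\xi)(\rho J)=\rho^{-3}(\Box+2)\big(P-T(V)\big)=\frac2{\rho^3}\Big(\sum_{i,j}B_{ij}\,N_i\cdot N_j-T(V)\Big),$$
where $B$ is evaluated at the volumes $V$. By hypothesis, this is nonnegative on $\Gamma$.

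Let $\bar J(r,\rho)$ be the mean of $J(\cdot,\rho)$ over $|\xi|=r$, and put $U=r\rho\bar J$. Then $U_{\rho\rho}-U_{rr}\ge0$ along $r=1-\rho$. Hence
$$\Theta(\rho)=(U_\rho+U_r)(1-\rho,\rho)$$
is nondecreasing, and $\Theta(1)=J(0,1)=P(\Omega)-T(v)$. With $h(\rho)=\bar J(1-\rho,\rho)$, we have
$$\Theta=h+\rho(1-\rho)\big(h'+2\bar J_r\big).\tag{13}$$

It remains to let $\rho\to0$. Put $T_\rho(u)=\rho^{-2}T(\rho^3u)$. By (S2) and (S3), $T_\rho$ and $DT_\rho$ are bounded on compact subsets of $(0,\infty)^k$, uniformly for $\rho\le1$. So $J$ and $\nabla_\xi J$ are bounded on $\Gamma$. Since $h$ is bounded, there is a sequence $\rho_m\to0$ with $\rho_mh'(\rho_m)\to0$. By (13),
$$P(\Omega)-T(v)\ge\liminf_{\rho\to0}h(\rho).$$

Finally, scale a Euclidean standard cluster of volumes $u$ by $\rho/2$, and view it in the Poincaré ball. It is a hyperbolic standard cluster. Its volumes are at least $\rho^3u_i$, and its perimeter is $\rho^2(T_E(u)+o(1))$. Since $T$ is increasing in each variable, $\limsup_{\rho\to0}T_\rho(u)\le T_E(u)$. Together with the bound on $DT_\rho$, this gives
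$$\liminf_{\rho\to0}J\big((1-\rho)\zeta,\rho\big)\ge J_E(\zeta).$$
Fatou's lemma proves (12). ∎

Whenever (12) holds, (E2) gives $P(\Omega)\ge T(v)$. If equality holds, then $J_E(\zeta)=0$ for some $\zeta$, so $\Omega^\zeta$ is a Euclidean standard cluster. Then $\Omega$ is a bounded Möbius image of the simplicial partition, and hence is standard.

**Proof of Theorem A.** By (E1), it suffices to treat a minimizing cluster, which is bounded. For $k=3$, Theorem C holds at all volumes, so Proposition 6 applies. The minimizer therefore has perimeter $T(v)$ and is standard. ∎

**Proof of Theorem B.** For $(\xi,\rho)\in\Gamma$ and $|x|>1$,
$$|x-\xi|^2-\rho^2\ge(|x|-1)(|x|-1+2\rho)\ge\rho(|x|^2-1).$$
So $V_i(\xi,\rho)\le v_i$ on $\Gamma$. Choose $v_*$ smaller than the volume of a ball of radius $\operatorname{arccoth}\kappa_*$. If $\sum v_i\le v_*$, then (S3) shows that Theorem C applies on all of $\Gamma$. Part 1 now follows exactly as Theorem A did.

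For part 2, place $A$ in a compact subset of $\{1<|x|<\infty\}$. There is $\rho_0>0$ such that $A$ has $g_{\xi,\rho}$-volume at most $v_*$ on $\Gamma\cap\{\rho\le\rho_0\}$. Theorem C gives (1) there.

The cluster $\Omega^*$ is standard in every metric on $\Gamma$, so it satisfies (C) there. On the compact set $\Gamma\cap\{\rho\ge\rho_0\}$, the volumes and moments of a cluster in $A$ are uniformly close to those of $\Omega^*$ when the two clusters are close in $L^1$. Since (C) is open, Lemma 3 gives (1) on this set as well. Proposition 6 completes the proof. ∎
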